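# Convergence to pulsating fronts for bistable and ignition equations in multidimensional periodic media

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider periodic reaction–diffusion–advection equations of bistable or ignition type in $\mathbb R^N$, $N\ge2$. We prove that an invading solution with compactly supported initial datum converges in profile to a pulsating front in every direction in which the Wulff shape has a tangent plane. This answers a question of Guo, Hamel and Rossi. At a corner of the Wulff shape, every asymptotic profile travels with the velocity of the corner, but it need not be a pulsating front. We also prove the bistable and ignition cases of the Hamel–Rossi conjecture on asymptotic one-dimensional symmetry.

## 1. Introduction

We study solutions with values in $[0,1]$ of
$$u_t=Lu+f(x,u),\qquad L=\operatorname{div}(A(x)\nabla)+q(x)\cdot\nabla,\qquad x\in\mathbb R^N,\ N\ge2,\tag{1.1}$$
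under the hypotheses of Guo, Hamel and Rossi [GHR1]. All coefficients are $\mathbb Z^N$-periodic in $x$. The matrix $A\in C^{1,\alpha}$ is symmetric positive definite. The field $q\in C^1$ is divergence free and has mean zero. The functions $f$ and $f_u$ belong to $C^{0,\alpha}(\mathbb R^N\times[0,1])$, and $f(x,0)=f(x,1)=0$. Throughout we assume:

**(H1)** For some $\delta\in(0,1/2)$, $f(x,\cdot)$ is nonincreasing on $[0,\delta]$ and decreasing on $[1-\delta,1]$.

**(H2)** For each unit vector $e$ there is a *pulsating front* with speed $c(e)>0$. This is an entire solution $\phi_e(t,x)=\Phi_e(x,x\cdot e-c(e)t)$, where $\Phi_e$ is periodic in its first variable, and $\Phi_e(\cdot,-\infty)=1$, $\Phi_e(\cdot,+\infty)=0$ uniformly.

These hypotheses cover ignition reactions that decrease near $1$ [BH1], and bistable reactions whose fronts have positive speeds.

Write $\hat x=x/|x|$. The *Wulff shape* is
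$$W=\{x:\ x\cdot e<c(e)\text{ for all unit vectors }e\}.$$
For $z\in\overline W$ put
$$P(z)=\{e/c(e):\ |e|=1,\ z\cdot e=c(e)\}.$$
We call $z\in\partial W$ *regular* if $W$ has a unique outer unit normal $\nu(z)$ at $z$. In that case $P(z)=\{\nu(z)/c(\nu(z))\}$.

A solution is *invading* if it tends to $1$ locally uniformly. Let $\Omega(u)$ be the set of locally uniform limits of $u(t_n,x_n+\cdot)$ with $t_n\to\infty$. Let $\Omega_e(u)$ be the subset obtained with $\hat x_n\to e$. Finally put
$$\mathcal F_e=\{\phi_e(t,\cdot+y):t\in\mathbb R,\ y\in\mathbb R^N\}.$$

### Previous results

Let $u$ be invading, with compactly supported datum. Its asymptotic shape is $W$ [R1]. Convergence of its profile to fronts is known for homogeneous equations (see [U]) and for periodic equations in dimension one (see the references in [GHR1]). For periodic equations with $N\ge2$, it is described as a fundamental open problem in [GHR1] and in the 2026 survey [R2].

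The best previous result is [GHR1, Corollary 1.7]:
$$\Omega_{\hat z}(u)\supset\mathcal F_e\cup\{0,1\}\qquad\text{if }z\in\partial W\text{ and }z\cdot e=c(e).\tag{1.2}$$
Thus fronts appear along *some* sequences, but other profiles are not excluded. Both papers ask whether $\Omega(u)=\bigcup_e\mathcal F_e\cup\{0,1\}$ when $\partial W$ is differentiable.

### New results

**Theorem 1.** *Let $u$ be an invading solution with compactly supported datum.*

*(a) If $z\in\partial W$ is regular, then $\Omega_{\hat z}(u)=\mathcal F_{\nu(z)}\cup\{0,1\}$. In particular, if $\partial W$ is differentiable, then $\Omega(u)=\bigcup_e\mathcal F_e\cup\{0,1\}$.*

*(b) Let $\Gamma\subset\partial W$ be a compact set of regular points. On the cone $\Sigma=\{rz:r>0,\ z\in\Gamma\}$ put $\nu(rz)=\nu(z)$. There is a function $\vartheta(x)=o(|x|)$ such that, for every $r>0$,*
$$\sup_{t>0,\ |y-x|\le r}\big|u(t,y)-\phi_{\nu(x)}(t-\vartheta(x),y)\big|\longrightarrow0\qquad\text{as }|x|\to\infty,\ x\in\Sigma .$$

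No curvature condition on $W$ and no differentiability of $c$ is assumed.

To describe corners, let $\mathcal A$ be the set of entire solutions that are locally uniform limits of $u(t_n+\cdot,j_n+\cdot)$, with $t_n\to\infty$ and $j_n\in\mathbb Z^N$. Let $\mathcal A_z$ consist of those obtained with $j_n/t_n\to z$. A limit other than $0$ and $1$ is called *nontrivial*.

**Theorem 2.** *Let $u$ be as in Theorem 1.*

*(a) Every nontrivial $v\in\mathcal A$ lies in $\mathcal A_z$ for some $z\in\partial W$. For every $z\in\partial W$, $v\in\mathcal A_z$ and $k\in\mathbb Z^N$,*
$$v(t+\tau,x+k)\ge v(t,x)\qquad\text{whenever }\tau\ge\max_{p\in P(z)}p\cdot k.\tag{1.3}$$
*Moreover $v(t,x)=\mathcal V(x,x-tz)$, where $\mathcal V$ is Lipschitz and periodic in its first variable.*

*(b) If $c$ is not the support function of $W$, then $\mathcal A$ contains a nontrivial element that is not a pulsating front.*

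The situation in (b) occurs for some bistable equations; see [DG, GR] and the discussion in [GHR2, Section 1.2].

Our last result concerns unbounded supports. For $U\subset\mathbb R^N$ write $d_U=\operatorname{dist}(\cdot,U)$ and $U_r=\{x\in U:\operatorname{dist}(x,\partial U)\ge r\}$. The *opening condition* of Hamel and Rossi is
$$\limsup_{d_U(x)\to\infty}\ \sup_{\pi,\,\xi}\ \widehat{x-\pi}\cdot\widehat{\xi-\pi}\le0,\tag{1.4}$$
where $\pi$ runs over the points of $\overline U$ nearest to $x$, and $\xi\in U\setminus\{\pi\}$. It holds, for example, if $U$ is at finite Hausdorff distance from a convex set.

Under (1.4), Hamel and Rossi [HR2] proved for the homogeneous Fisher–KPP equation that all elements of $\Omega(u)$ are one-dimensional, and either constant or strictly monotone. They conjectured this for all reactions with the invasion property. Below, $r_0$ is the invasion radius from (K2) in Section 2.

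**Theorem 3.** *Let $u_0=\mathbf 1_U$, where $U$ is a Borel set satisfying (1.4), $U_{r_0}\neq\emptyset$ and $d_H(U,U_{r_0})<\infty$. Assume one of the following.*

*(a) The equation is $u_t=\Delta u+f(u)$.*

*(b) $\partial W$ is differentiable, and either $\min_xf(x,s)<0$ for all small $s>0$, or $f$ is of ignition type. The latter means that $f\ge0$ and, for some $s_0\in(0,1)$, $f(\cdot,s)\equiv0$ for $s\le s_0$ and $f(\cdot,s)\not\equiv0$ for $s_0<s<1$.*

*Then $\Omega(u)\subset\bigcup_e\mathcal F_e\cup\{0,1\}$.*

In case (a) the fronts are planar and strictly monotone. So Theorem 3 proves the Hamel–Rossi conjecture for all $f$ satisfying (H1)–(H2), and it identifies the profiles. We do not treat monostable reactions, and we do not determine the precise growth of $\vartheta$.

### Method

We start from the idea of K. Wang [W]. Invasion forces a level set near $1$ to lie close to a Lipschitz graph $t=h(x)$. The sliding method then turns large-scale information about $h$ into exact rigidity. Wang works with entire solutions of a homogeneous equation, and assumes uniform decay ahead of the graph. We prove that decay in Section 3.

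The main difficulty is that the shape theorem determines $h$ only up to $o(|x|)$. This says nothing about the slope of $h$ at intermediate scales. In Section 5 we compare $u$ with a slight dilation of itself and control all these scales at once. Since dilations do not preserve the medium, we replace them by lattice translations and a penalised time shift.

The penalisation is a lattice version of the doubling of variables of Crandall and Lions [CL]. We also use barriers of Fife–McLeod type [FM], exponential weights as in [S], and sliding arguments of the kind used in [BH2].

## 2. Preliminaries

We use the following known results.

**(K1)** [GHR1, Proposition 2.2] The speed $c(e)$ is unique and continuous in $e$. The front $\phi_e$ is unique up to time shifts, and $\partial_t\phi_e>0$. With the normalisation $\phi_e(0,0)=1/2$, the map $e\mapsto\Phi_e$ is continuous into $L^\infty$.

**(K2)** [DR], [GHR1, Proposition 2.3 and the discussion following it] There are $\theta\in(0,1)$ and $r_0,c_0>0$ such that $u_0\ge\theta$ on $B_{r_0}(x_0)$ implies $\inf_{|x-x_0|\le c_0t}u(t,x)\to1$.

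By comparison and periodicity, after enlarging $r_0$, this convergence is uniform in $u_0$ and $x_0$. In the homogeneous case, continuous dependence shows that $r_0$ can be any radius for which $\mathbf 1_{B_{r_0}}$ invades.

**(K3)** [R1] For an invading solution with compactly supported datum, $u(t,tx)\to1$ locally uniformly in $W$, and $u(t,tx)\to0$ locally uniformly outside $\overline W$.

**(K4)** ([HR1, Theorem 2.4] in case (a), [GHR2, Proposition 1.8 and Theorem 1.9] in case (b).) Under the hypotheses of Theorem 3,
$$d_H\big(\{u(t,\cdot)>s\},\,U+tW\big)=o(t)\qquad\text{for each }s\in(0,1).$$

### Conventions

Put $\mathcal H=\partial_t-L$ and $\Lambda=\|f_u\|_\infty$. For $a\ge1$ put $\langle x\rangle_a=(a^2+|x|^2)^{1/2}$. Its gradient is bounded by $1$ and its Hessian by $1/a$. The *slowness* of $\phi_e$ is $p=e/c(e)$, so that $\phi_e(t+p\cdot j,x+j)=\phi_e(t,x)$ for $j\in\mathbb Z^N$.

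To *recentre* at $(t_n,x_n)$ means to translate by $(t_n,j_n)$, where $j_n\in\mathbb Z^N$ and $x_n-j_n\in[0,1)^N$, and to pass to a convergent subsequence. We write $x_*=\lim(x_n-j_n)$.

Two entire solutions that are ordered for $t\le0$ and touch at $t=0$ coincide, by the strong maximum principle and forward uniqueness. We use the weak maximum principle in the following form: if $w$ is bounded above, $w\le0$ initially, and $\mathcal Hw\le0$ on $\{w>0\}$, then $w\le0$.

Interior Schauder estimates, applied to a solution $v$ and then to $v_t$, give
$$(|v_t|+|\nabla v_t|+|v_{tt}|)(t,x)\le C\sup_{(t-1,t]\times B_1(x)}v.\tag{2.1}$$
They also show that recentred solutions and their time derivatives converge in $C^{1,2}_{\rm loc}$.

If $u_0=0$ outside $U+B_r$, then for each $m>0$
$$u(t,x)\le C_m\,e^{C_mt-m\,d_U(x)}.\tag{2.2}$$
Indeed $\mathcal Hu\le\Lambda u$, and the right side is a barrier once $d_U$ is mollified.

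**Lemma 4 (weights).** *For each $\ell$ there are $C,\lambda_0>0$ with the following property. For every $\ell$-Lipschitz function $g$ there is $\tilde g$ such that $\|\tilde g-g\|_\infty+\|\nabla\tilde g\|_{C^{1,\alpha}}\le C$ and*
$$\mathcal He^{\lambda(t-\tilde g)}\ge\tfrac\lambda2e^{\lambda(t-\tilde g)}\qquad(0<\lambda\le\lambda_0).$$

*Proof.* On the torus, the kernel of $L^*$ consists of the constants, and $Lx_i$ has mean zero. Hence there are periodic $\chi_i\in C^{2,\alpha}$ with $L(x_i+\chi_i)=0$.

Let $g_r$ be the mollification of $g$ at scale $r\ge1$, and put $\tilde g=g_r+\chi\cdot\nabla g_r$. The terms of $L\tilde g$ containing only first derivatives of $g_r$ cancel. Thus $|L\tilde g|\le C\ell/r\le1/4$ for a suitable $r=r(\ell)$. The claim follows from
$$\mathcal He^{\lambda(t-\tilde g)}=\lambda\,(1+L\tilde g-\lambda A\nabla\tilde g\cdot\nabla\tilde g)\,e^{\lambda(t-\tilde g)}.\qquad\square$$

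**Lemma 5 (comparison in the tails).** *Let $v,w$ be solutions on $\{t\le t_0\}$. Suppose that $v\to0$ uniformly as $t-g(x)\to-\infty$, for some Lipschitz $g$. Suppose also that at each point at least one of $v\le w$, $v\le\delta$, $w\ge1-\delta$ holds. Then $v\le w$.*

*Proof.* By (H1), $\mathcal H(v-w)\le0$ on $\{v>w\}$. Let $\rho=e^{\lambda(t-\tilde g)}$ be given by Lemma 4. For each $\varepsilon>0$ we have $v-w-\varepsilon\le C_\varepsilon\rho$ everywhere. The maximum principle gives $v-w-\varepsilon\le C_\varepsilon e^{-\lambda(t-s)/2}\rho$ for $s\le t\le t_0$. Let $s\to-\infty$, and then $\varepsilon\to0$. $\square$

Put $\kappa(p)=|p|\,c(\hat p)$ and $\kappa(0)=0$. Part (b) of the next lemma is close to an argument in [R1].

**Lemma 6.** *Let $v,w$ be entire solutions and let $\mu>0$.*

*(a) If $\kappa(p)\le1$, $\sup v<1$, and $v\le Ce^{\mu(t-p\cdot x)}$ for $t\le0$, then $v\equiv0$. For $p=0$ the condition $\sup v<1$ is not needed.*

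*(b) If $\kappa(p)>1$ and $w\to1$ uniformly as $t-p\cdot x\to+\infty$, then $w\equiv1$.*

*Proof.* The case $p=0$ follows because the constants in $[0,\delta]$ are supersolutions. Let $p\ne0$, and put $\kappa=\kappa(p)$, $\zeta=t-p\cdot x/\kappa$ and $\phi^s=\phi_{\hat p}(\cdot+s,\cdot)$. The slowness of $\phi^s$ is $p/\kappa$, and
$$t-p\cdot x=\kappa\zeta+(1-\kappa)t.\tag{2.3}$$
All comparisons below take place on $\{t\le0\}$.

(a) By (2.3), $v\to0$ as $\zeta\to-\infty$. Lemma 5 gives $v\le\phi^s$ for large $s$. If $v\not\equiv0$, there is a least such $s$. Choose $R$ so that $v\le\delta$ for $\zeta\le-R$ and $\phi^{s-1}\ge1-\delta$ for $\zeta\ge R$.

If $\phi^s-v$ had a positive infimum on $\{|\zeta|\le R\}$, Lemma 5 would allow us to decrease $s$. So $\phi^s-v\to0$ along a sequence in that strip. After recentring there, the limit of $v$ touches a time shift of $\phi_{\hat p}$ from below, and therefore equals it. This contradicts $\sup v<1$.

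(b) By (2.3), $w\to1$ as $\zeta\to+\infty$. Hence $\phi^s\le w$ for very negative $s$. If $w\not\equiv1$, there is a greatest such $s$. As in (a), recentring at suitable points with $t_n\le0$ and $\zeta_n$ bounded gives a limit $w_\infty$ equal to a time shift of $\phi_{\hat p}$.

By (2.3), $t_n-p\cdot x_n$ is bounded below. So $w_\infty\to1$ as $t-p\cdot x\to+\infty$. This is false for a shift of $\phi_{\hat p}$, as one sees by taking $\zeta=0$ and $t\to-\infty$. $\square$

## 3. The transition takes a bounded time

Let $U\ne\emptyset$. We call a solution *$U$-admissible* if $u_0=0$ outside $U+B_r$ for some $r$, and $u(t,\cdot)\to1$ uniformly on $U$. The solutions in Theorems 1 and 2 are $\{0\}$-admissible. The solution in Theorem 3 is $U$-admissible by (K2).

The next result is an analogue, in periodic media and all dimensions, of Zlatoš's bounded-width theorem for ignition reactions in dimensions at most three [Z].

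**Proposition 7.** *Let $u$ be $U$-admissible. There are $\lambda>0$ and a function $h\ge1$, bounded on $U$ and with $\nabla h$ bounded in $C^{1,\alpha}$, such that $\rho=e^{\lambda(t-h(x))}$ satisfies*
$$\mathcal H\rho\ge\tfrac\lambda2\rho,\qquad u\le C\rho^2,\qquad u\to1\ \text{ uniformly as }t-h(x)\to+\infty.\tag{3.1}$$

*Proof.* **Step 1: the graph.** This step follows [W]. By compactness and the strong maximum principle, there is $\beta<1$ such that $u(t,x)\ge\beta$ with $t\ge1$ implies $u(t,\cdot)\ge\theta$ on $B_{r_0}(x)$. Put
$$h_0(x)=\min\{t\ge1:u(t,x)\ge\beta\}.$$
This function is bounded on $U$. By (K2) it is finite, $u\to1$ uniformly as $t-h_0\to+\infty$, and
$$h_0(y)\le h_0(x)+C(1+|x-y|).$$
So $h_0$ is at bounded distance from the Lipschitz function $\inf_y(h_0(y)+C|\cdot-y|)$. Apply Lemma 4 to that function and add a constant to obtain $h\geq1$.

The first and third assertions of (3.1) hold for all small $\lambda$. Moreover
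$$u(t,x)<\beta\qquad\text{for }1\le t<h(x)-C.\tag{3.2}$$
Let $\ell\ge1$ be a Lipschitz constant of $h$.

**Step 2: a barrier.** Suppose that $g$ is $2\ell$-Lipschitz, that $g\le0$ on $U+B_r$, and that $t\ge g(x)$ on $\{u\ge\delta,\ 0<t\le t_1\}$. Since $\mathcal Hu\le0$ where $u<\delta$, Lemma 4 and the maximum principle give
$$u\le Ce^{\mu(t-g(x))}\qquad\text{for }t\le t_1,\tag{3.3}$$
with $C,\mu>0$ independent of $g$ and $t_1$.

**Step 3: doubling.** Put $\Psi_a=2\ell\langle\cdot\rangle_a$ and
$$m(a,t_1)=\sup\{h(y)-\Psi_a(x-y)-t:\ 0<t\le t_1,\ u(t,x)\ge\delta,\ y\in\mathbb R^N\}.$$
We have $h(y)-\Psi_a(x-y)\le h(x)\le C+\ell d_U(x)$. Hence $m(a,t_1)<\infty$ by (2.2).

Suppose that $m(a,\cdot)$ is bounded above for some $a$. Taking $y=x$ shows that (3.3) applies to $g=h-C$ for all $t_1$. As $u\le1$, this gives $u\le C\rho^2$ for $\lambda\le\mu/2$, and we are done.

Otherwise there are $t_{1,n}$ with $m_n:=m(n,t_{1,n})\to\infty$. Choose $(t_n,x_n,y_n)$ attaining $m_n$ up to an error $1$. We may assume that $-\nabla\Psi_n(x_n-y_n)\to p$. We have $h(x_n)-t_n\ge m_n-1\to\infty$. Hence $d_U(x_n)\to\infty$, and $t_n\to\infty$ by (2.2).

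Recentre $u$ at $(t_n,x_n)$ and call the limit $v$. Then $v(0,x_*)\ge\delta$, and $v\le\beta$ by (3.2). For large $n$, (3.3) applies to
$$g_n(x)=h(y_n)-\Psi_n(x-y_n)-m_n.$$
Since $g_n(x_n)\ge t_n-1$ and $D^2\Psi_n\to0$, we get $v\le Ce^{\mu(t-p\cdot x)}$ for $t\le0$. Lemma 6(a) forces $\kappa(p)>1$.

On the other hand, the choice of $y_n$ gives, locally uniformly in $y$,
$$h(y_n+y)-h(y_n)\le1+\Psi_n(x_n-y_n-y)-\Psi_n(x_n-y_n)=1+p\cdot y+o(1).$$
Also $h(y_n)\ge m_n-1\to\infty$. Recentre $u$ at $(h(y_n),y_n)$. The limit $w$ tends to $1$ uniformly as $t-p\cdot x\to+\infty$, and $w\not\equiv1$ by (3.2). This contradicts Lemma 6(b). $\square$

We call $h$ an *arrival function* of $u$. Fix $R>0$ such that
$$u+\rho\le\delta\ \text{ if }t-h\le-R,\qquad u\ge1-\delta\ \text{ if }t-h\ge R.\tag{3.4}$$
By (2.1),
$$|u_t|+|\nabla u_t|+|u_{tt}|\le C\min(1,\rho^2)\qquad(t\ge2).\tag{3.5}$$

Define $\mathcal A$ as in the introduction. A limit $v$ along $(t_n,j_n)$ is nontrivial exactly when $t_n-h(j_n)$ is bounded. In that case a subsequence of $h(j_n+\cdot)-t_n$ converges in $C^2_{\rm loc}$ to some $g$.

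The pair $(v,g)$ then satisfies (3.1), (3.4) and (3.5) on $\mathbb R\times\mathbb R^N$, with the same constants and modulus, and $\nabla g$ has the same bounds as $\nabla h$. Any $g$ with these properties is called an arrival function of $v$. This notion is preserved by time shifts and lattice translations, and by limits in which $g(0)$ stays bounded.

## 4. Pulsating fronts control all limits

Suppose that a nontrivial $V\in\mathcal A$, with arrival function $g$, satisfies
$$V(t+p\cdot j,x+j)=V(t,x)\qquad\text{for all }j\in\mathbb Z^N.\tag{4.1}$$
Taking $t=g(x)+R$ and using (3.4) gives $g(x+j)\le g(x)+p\cdot j+2R$. Hence $|p|\le\ell$ and
$$|g(x)-g(y)-p\cdot(x-y)|\le C,\tag{4.2}$$
with $C$ independent of $V$. Lemma 6(a) excludes $p=0$. Thus $V$ is a pulsating front with direction $\hat p$ and speed $1/|p|$. By (K1), it is a time shift of $\phi_{\hat p}$ and has slowness $p$.

**Proposition 8.** *Let $X\subset\mathcal A$ be closed, invariant under translations by $\mathbb R\times\mathbb Z^N$, and contain a nontrivial element. For each $k\in\mathbb Z^N$, the set $X$ contains a pulsating front whose slowness $p$ satisfies*
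$$v(t+\tau,x+k)\ge v(t,x)\qquad\text{for all }v\in X\text{ and }\tau\ge p\cdot k.$$

*Proof.* Call $\tau$ *good* if the inequality holds everywhere for all $v\in X$. By (3.4) and Lemma 5, every $\tau\ge2R+\ell|k|$ is good. Very negative $\tau$ are not good, since $v(\tau,k)\to0<v(0,0)$ for nontrivial $v$. Let $\tau_*$ be the least number such that all $\tau\ge\tau_*$ are good.

Consider the infimum of $v(t+\tau_*,x+k)-v(t,x)$ over nontrivial $v\in X$, their arrival functions $g$, and the points of the strip
$$|t-g(x)|\le R+1+|\tau_*|+\ell|k|.$$
Suppose it is positive. Since $v_t$ is uniformly bounded, the inequality persists in these strips for all $\tau$ slightly below $\tau_*$. Outside the strips, either $v(t,x)\le\delta$ or $v(t+\tau,x+k)\ge1-\delta$. By Lemma 5 these $\tau$ are good, a contradiction.

So the infimum is zero. Recentring along a minimising sequence and applying the strong maximum principle, we find a nontrivial element of
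$$X_0=\{v\in X:\ v(\cdot+\tau_*,\cdot+k)\equiv v\}.$$
The set $X_0$ is again closed and invariant. Repeat the argument in $X_0$ with the first coordinate vector in place of $k$, then in the resulting subset with the second coordinate vector, and so on.

After $N$ steps we obtain a nontrivial $V\in X_0$ satisfying (4.1) for some $p$. It is a pulsating front. Since it is strictly increasing in time, $\tau_*=p\cdot k$. $\square$

Taking $X=\mathcal A$ and $k=0$ shows that $v_t\ge0$ for all $v\in\mathcal A$. For nontrivial $v$, the strong maximum principle gives $v_t>0$. By compactness, for each $r$ the function $u_t$ has a positive lower bound on $\{|t-h|\le r\}$ at large times.

Consequently there are $K,T_0$ such that, for $t\ge T_0$,
$$Ku_t\ge\Lambda\rho\ \text{ where }|t-h|\le R,\qquad Ku_t\ge-\tfrac\lambda4\rho\ \text{ everywhere}.\tag{4.3}$$
To see this, first choose $K$ for the first inequality. By (3.5), the second holds outside some strip $|t-h|\le r$. Inside that strip, $u_t>0$ at large times.

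**Lemma 9.** *The arrival functions of two $U$-admissible solutions $u,u'$ differ by a bounded function.*

*Proof.* Put $\varepsilon(t)=e^{-\lambda t/4}$ and $s(t)=M+t+K\int_0^t\varepsilon$, where $M\ge T_0$. Define
$$w(t,x)=u(s(t),x)+\varepsilon(t)\rho(s(t),x).$$
Evaluate $u$ and $\rho$ at $(s(t),x)$. Where $w<1$,
$$\mathcal Hw\ge f(x,u)+\varepsilon\big(Ku_t+\tfrac\lambda4\rho\big)\ge f(x,w).$$
The last inequality follows from (4.3), together with (3.4) and (H1) when $|s-h|>R$.

For large $M$ we have $w(0,\cdot)\ge1$ on the support of $u_0'$. Hence $u'\le w$. Take $t=h'(x)+R'$, where $h',R'$ belong to $u'$. Then $(u+\rho)(s(t),x)\ge1-\delta$, so $s(t)>h(x)-R$ by (3.4). Thus $h\le h'+C$. Now exchange $u$ and $u'$. $\square$

## 5. The dilation inequality

We say that $U$ is *asymptotically convex* if for every $\varepsilon>0$ there is $d$ such that
$$d_U(y)\le d+\varepsilon|y-\xi'|\qquad\text{for all }\xi,\xi'\in U\text{ and }y\in[\xi',\xi].\tag{5.1}$$
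The set $\{0\}$ has this property.

So does every set satisfying (1.4). Indeed, let $\varepsilon\le1$, and choose $d>0$ so that the supremum in (1.4) is at most $\varepsilon$ where $d_U\ge d$. Let $y\in[\xi',\xi]$ satisfy $d_U(y)\ge d$, and let $\pi$ be a point of $\overline U$ nearest to $y$. Then
$$\widehat{y-\pi}\cdot(\xi-y)\le\varepsilon|\xi-\pi|-|y-\pi|\le\varepsilon|\xi-y|.$$
So along the segment from $\xi'$ to $\xi$, the upper right derivative of $d_U$ is at most $\varepsilon$ wherever $d_U\ge d$. This gives (5.1).

The following is our main estimate. Its essential feature is that $C_\eta$ does not depend on $\sigma$.

**Proposition 10.** *Let $U$ be asymptotically convex and let $u$ be $U$-admissible. For each $\eta\in(0,1)$ there are $\sigma_\eta,C_\eta>0$ with the following property. If $\xi\in U$, $x\in\mathbb R^N$, $0<\sigma\le\sigma_\eta$ and $x^\sigma=x+\sigma(x-\xi)$, then*
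$$h(x^\sigma)-h(x)\ge(1-\eta)\sigma h(x^\sigma)-\eta\sigma|x-\xi|-C_\eta.\tag{5.2}$$

*Proof.* By (K2) and Lemma 9, we may assume that $u_0=\theta\mathbf 1_{U+B_{r_0}}$.

Put $\mu=\lambda/2$. By (3.5) there is $C_1\geq1$ such that
$$|L(\omega\cdot x)\,u_t+2A\omega\cdot\nabla u_t|\le C_1\mu\rho\qquad(t\ge2,\ |\omega|\le1).\tag{5.3}$$
Fix $\gamma=\eta\min\{1,1/(2C_1K)\}$.

For $\xi\in U$, $a\ge1$, $\sigma\in(0,1)$, $M\ge2$ and $k\in\mathbb Z^N$, define
$$s=s_{k,M}(t,x)=\big(1-(1-\eta)\sigma\big)t+\Psi_a\big(k-\sigma(x-\xi)\big)+\gamma\sigma\langle x-\xi\rangle_a+M,$$
where $\Psi_a=2\ell\langle\cdot\rangle_a$ as before. Put
$$\bar u=u(s,x),\qquad\bar\rho=\rho(s,x),\qquad D_{k,M}=\bar u+\sigma\bar\rho-u(t,x+k).$$
We will show that $D_{k,M}\ge0$ for all $k$, with $M$ bounded independently of $\xi$ and $\sigma$.

**Step 1: two estimates.** For any function $w$, the chain rule gives
$$\mathcal H[w(s,x)]=(\mathcal Hw)(s,x)+E[w],$$
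where
$$E[w]=(s_t-1-Ls)\,w_t-2A\nabla s\cdot\nabla w_t-(A\nabla s\cdot\nabla s)\,w_{tt}\tag{5.4}$$
and the derivatives of $w$ are evaluated at $(s,x)$.

We have $|s_t-1|+|\nabla s|+|D^2s|\le C\sigma$. Hence $|E[u]|\le C\sigma\min(1,\bar\rho^2)$ and $|E[\rho]|\le C\sigma\bar\rho$. So there are $\sigma_0>0$ and $R_1\ge R$, independent of the parameters, such that for $\sigma\le\sigma_0$
$$\mathcal H(\bar u+\sigma\bar\rho)\ge f(x,\bar u)\qquad\text{where }|s-h(x)|\ge R_1.\tag{5.5}$$
From now on $\sigma\le\sigma_0$.

Next we claim that
$$s_{k,M}(t,x)-h(x)\ge M-C_\gamma-2\ell\,d_U(x+k)\qquad(t\ge0),\tag{5.6}$$
with $C_\gamma$ independent of $\xi,a,\sigma,M,k$.

Put $b=k-\sigma(x-\xi)$. Choose $\xi'\in U$ with $|x+k-\xi'|\le d_U(x+k)+1$, and let $x'=\xi+(\xi'-\xi)/(1+\sigma)$. Then
$$x-x'=\frac{x+k-\xi'-b}{1+\sigma},\qquad|x'-\xi'|=\sigma|x'-\xi|.$$
Apply (5.1) at $x'$ with $\varepsilon=\gamma/\ell$. We get
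$$d_U(x)\le d+\tfrac\gamma\ell\sigma|x-\xi|+2\big(|b|+d_U(x+k)+1\big).$$
Since $h\le C+\ell d_U$, this proves (5.6).

**Step 2: sliding.** Fix $t_1>0$. By (5.6), and by (2.2) with $m=2\ell\lambda$, we have $\sigma\bar\rho\ge u(t,x+k)$ for all $t\le t_1$, $x$ and $k$, once $M$ is large. Hence there is a least
$$M_*=M_*(\xi,a,\sigma,t_1)\ge2$$
such that $D_{k,M_*}\ge0$ on $(0,t_1]\times\mathbb R^N$ for all $k$.

By (5.6) and (3.1), there is $M_0\ge2$, independent of $\xi,a,\sigma,t_1$, such that $\bar u(0,x)\ge\theta$ whenever $M\ge M_0$ and $x+k\in U+B_{r_0}$. Thus $D_{k,M}\ge0$ at $t=0$ for $M\ge M_0$.

We claim that if $M_*\ge M_0+1$, then
$$\inf\{D_{k,M_*}(t,x):\ k\in\mathbb Z^N,\ 0<t\le t_1,\ |s_{k,M_*}(t,x)-h(x)|\le R_1+1\}=0.\tag{5.7}$$
Suppose not. Then $D_{k,M}\ge0$ on this same set for some $M\in(M_*-1,M_*)$, because $\partial_MD$ is uniformly bounded there.

Consider a point outside this set at which $D_{k,M}<0$. There (5.5) applies with parameter $M$, and there are two cases.

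- If $s_{k,M_*}-h>R_1+1$, then $1-\delta\le\bar u<u(t,x+k)$.
- If $s_{k,M_*}-h<-R_1-1$, then $\bar u<u(t,x+k)\le(u+\rho)(s_{k,M_*},x)\le\delta$.

In both cases (H1) gives $\mathcal HD_{k,M}\ge0$. The maximum principle yields $D_{k,M}\ge0$ for all $k$, contrary to the minimality of $M_*$. This proves (5.7).

We now prove the following assertion.

$(*)$ *There are $a,\sigma_\eta,M_1$ such that $M_*(\xi,a,\sigma,t_1)\le M_1$ for all $\xi\in U$, $\sigma\le\sigma_\eta$ and $t_1>0$.*

**Step 3: if $(*)$ fails, the contact profile is a pulsating front.** Suppose $(*)$ fails. Then there are parameters $a_n=n$, $\sigma_n\to0$, $\xi_n$, $t_{1,n}$ with $M_n:=M_*\to\infty$. By (5.7), choose $(k_n,t_n,x_n)$ with $t_n\le t_{1,n}$ and
$$0\le D_{k_n,M_n}(t_n,x_n)\le\sigma_n/n,\qquad|s_n-h(x_n)|\le R_1+1,\tag{5.8}$$
where $s_n=s_{k_n,M_n}(t_n,x_n)\ge M_n$.

Recentre $u$ at $(s_n,x_n)$, using lattice points $j_n$. We obtain a nontrivial $V\in\mathcal A$, with arrival function $g=\lim(h(j_n+\cdot)-s_n)$.

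By (5.8), $u(t_n,x_n+k_n)\to V(0,x_*)>0$. By (5.6), $d_U(x_n+k_n)\to\infty$. So $t_n\to\infty$ by (2.2). Passing to a subsequence, we have $u(t_n+\cdot,j_n+k_n+\cdot)\to V'$ and
$$-\nabla\Psi_n\big(k_n-\sigma_n(x_n-\xi_n)\big)\to p,\qquad\frac{x_n-\xi_n}{\langle x_n-\xi_n\rangle_n}\to\omega,\qquad|\omega|\le1.$$

For each fixed $j\in\mathbb Z^N$,
$$s_{k_n+j,M_n}(t_n+t,j_n+x)-s_n\to t-p\cdot j$$
locally uniformly. Therefore $D_{k_n+j,M_n}\ge0$ yields
$$V'(t,x+j)\le V(t-p\cdot j,x)\qquad(t\le0).$$
For $j=0$ equality holds at $(0,x_*)$, so $V'=V$. Using both $j$ and $-j$, we then get equality for $t\le\min(0,p\cdot j)$. By forward uniqueness, equality holds for all $t$. Thus $V$ satisfies (4.1), and $g-p\cdot x$ is bounded by (4.2).

**Step 4: a contradiction at first order in $\sigma$.** Put
$$\mathcal L=\mathcal H-f_u(x,V),\qquad\varrho=e^{\lambda(t-g)}.$$
Then $\mathcal LV_t=0$ and $V_t>0$. Also $f_u(x,V)\le0$ where $|t-g|\ge R$. So (3.1) and (4.3) give
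$$\mathcal L\varrho+KV_t\ge\mu\varrho.\tag{5.9}$$

The functions
$$Y_n(t,x)=\sigma_n^{-1}D_{k_n,M_n}(t_n+t,j_n+x)$$
are nonnegative for $-t_n<t\le0$. They solve
$$(\mathcal H-b_n)Y_n=F_n:=\sigma_n^{-1}E[u]+(\mathcal H-b_n)\bar\rho.$$
Here $b_n$ is the difference quotient of $f$ between the two values of $u$ in $D$, and $b_n\to f_u(x,V)$ locally uniformly.

Let $m(t,x)=(\eta-1)t+(p+\gamma\omega)\cdot x$. In the recentred variables,
$$\sigma_n^{-1}(s_t-1)=m_t,\qquad\sigma_n^{-1}\nabla s\to\nabla m,\qquad\sigma_n^{-1}D^2s\to0.$$
So by (5.4), locally uniformly,
$$F_n\to F:=(m_t-Lm)V_t-2A\nabla m\cdot\nabla V_t+\mathcal L\varrho=\mathcal L(mV_t+\varrho).$$

Put $G=(p\cdot x-t)V_t+\varrho$. By (5.3),
$$F\ge\mathcal LG+\eta V_t-\gamma C_1\mu\varrho.\tag{5.10}$$
Since $g-p\cdot x$ is bounded, (3.5) gives $|G|\le C_2\varrho$ for some $C_2$. This is where Step 3 is used.

For $T>0$ and $t\in[-T,0]$, put $\tau=t+T$ and
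$$Q_1=e^{-\mu\tau}\varrho+\frac K\mu(1-e^{-\mu\tau})V_t,\qquad Q_2=\varrho+K\tau V_t.$$
By (5.9), $\mathcal LQ_1\ge0$ and $\mathcal LQ_2\ge\mu\varrho$. Define
$$Z=G+\eta\tau V_t-C_2Q_1-\gamma C_1Q_2.$$
Then $\mathcal LZ\le F$ by (5.10), and $Z(-T,\cdot)\le0$. Since $\gamma C_1K\le\eta/2$,
$$Z(0,x_*)\ge\tfrac\eta2\,T\,V_t(0,x_*)-C,$$
with $C$ independent of $T$. Fix $T$ so large that $Z(0,x_*)>0$.

On $[-T,0]\times\mathbb R^N$ we have $Z\le Ce^{\lambda\ell|x|}$. Let $\Xi=e^{C't+2\lambda\ell\langle x\rangle_1}$, with $C'$ so large that $\mathcal L\Xi>0$. For small $\varepsilon>0$ and then large $r$, the function $Z_\varepsilon=Z-\varepsilon\Xi$ has three properties:

- $Z_\varepsilon(0,x_*)>0$;
- $Z_\varepsilon\le0$ on the parabolic boundary of $[-T,0]\times\overline{B_r}$;
- $\mathcal LZ_\varepsilon<F$ on this compact cylinder.

For large $n$ we therefore have $(\mathcal H-b_n)Z_\varepsilon\le F_n$ in the cylinder, and so $Z_\varepsilon\le Y_n$ there. By (5.8), $Z_\varepsilon(0,x_n-j_n)\le1/n$. In the limit $Z_\varepsilon(0,x_*)\le0$, a contradiction. This proves $(*)$.

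**Step 5: conclusion.** Given $x$, $\xi$ and $\sigma\le\sigma_\eta$, choose $k\in\mathbb Z^N$ with $|k-\sigma(x-\xi)|\le\sqrt N$. Take $t=t_1=h(x+k)+R$. Then
$$(u+\rho)(s_{k,M_*},x)\ge u(t,x+k)\ge1-\delta,$$
so $s_{k,M_*}>h(x)-R$ by (3.4). By $(*)$,
$$h(x)\le\big(1-(1-\eta)\sigma\big)h(x+k)+\gamma\sigma|x-\xi|+C_\eta.$$
Since $\gamma\le\eta$ and $|h(x+k)-h(x^\sigma)|\le\ell\sqrt N$, this gives (5.2). $\square$

## 6. Proofs of the theorems

For a $U$-admissible solution, let $\mathcal A_z$ be the set of limits along sequences $(t_n,j_n)$ with $t_n\to\infty$ and $(j_n-\xi_n)/t_n\to z$ for some $\xi_n\in U$. For $U=\{0\}$ this is the earlier definition. The set $\mathcal A_z$ is invariant under $\mathbb R\times\mathbb Z^N$, and it is closed by a diagonal argument.

**Proposition 11.** *Let $U$ be asymptotically convex and let $u$ be $U$-admissible. Suppose that $z\in\overline W$ and that $\mathcal A_z$ has a nontrivial element. Then:*

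*(i) $z\in\partial W$, and every pulsating front in $\mathcal A_z$ has its slowness in $P(z)$;*

*(ii) every $v\in\mathcal A_z$ satisfies (1.3);*

*(iii) if $z$ is regular, every nontrivial $v\in\mathcal A_z$ is a time shift of $\phi_{\nu(z)}$.*

*Proof.* By Proposition 8, $\mathcal A_z$ contains a pulsating front. Let $V$ be any such front, with slowness $p$, obtained along $(t_n,j_n,\xi_n)$. We may assume that $h(j_n+\cdot)-t_n\to g$.

Fix $T>0$ and apply (5.2) with $x=j_n$, $\xi=\xi_n$ and $\sigma=T/t_n$. In the limit,
$$g(Tz)-g(0)\ge(1-\eta)T-\eta T|z|-C_\eta.$$
Use (4.2), divide by $T$, and let first $T\to\infty$ and then $\eta\to0$. We obtain $p\cdot z\ge1$.

But $p=e/c(e)$ for a unit vector $e$, and $z\in\overline W$ gives $p\cdot z\le1$. Hence $p\in P(z)$ and $z\in\partial W$. This is (i). Proposition 8 now gives (ii).

If $z$ is regular, then $P(z)=\{p\}$ with $p=\nu(z)/c(\nu(z))$. Applying (1.3) to $k$ and $-k$ gives (4.1), which proves (iii). $\square$

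For Theorems 1 and 2 we take $U=\{0\}$. By (2.2) and (3.4), $h(x)\to\infty$ as $|x|\to\infty$. If the limit along $(t_n,j_n)$ is nontrivial, then $j_n/t_n$ is bounded by (2.2), and (K3) gives
$$\operatorname{dist}(j_n/t_n,\partial W)\to0.\tag{6.1}$$

**Proof of Theorem 1.** (a) An element of $\Omega_{\hat z}(u)$ has the form $v(0,x_*+\cdot)$, where $v$ is obtained by recentring at $(t_n,x_n)$ with $\hat x_n\to\hat z$. If $v$ is nontrivial, (6.1) gives $j_n/t_n\to z$. By Proposition 11, $v$ is a time shift of $\phi_{\nu(z)}$. The reverse inclusion is (1.2).

The last assertion follows because $\Omega(u)=\bigcup_e\Omega_e(u)$ and every unit vector is an outer normal of $W$.

(b) Define $\vartheta(x)$ by
$$\phi_{\nu(x)}(h(x)-\vartheta(x),x)=u(h(x),x).$$
Let $x_n\in\Sigma$ with $|x_n|\to\infty$, and recentre at $(t_n,x_n)$ with $t_n=h(x_n)$. Along a subsequence, $x_n/t_n\to z\in\Gamma$ and $\nu_n:=\nu(x_n)\to\nu(z)$. By Proposition 11, the limit of $u$ is $\phi_{\nu(z)}(\cdot+s,\cdot)$ for some $s$.

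The corresponding translate of $\phi_{\nu_n}(\cdot-\vartheta(x_n),\cdot)$ is $\phi_{\nu_n}(\cdot+s_n,\cdot)$, where
$$s_n=t_n-\vartheta(x_n)-\nu_n\cdot j_n/c(\nu_n).$$
The definition of $\vartheta$ and (K1) force $s_n\to s$. So the difference in (b) tends to zero locally uniformly in the recentred variables. It does so uniformly in time, by (3.1) and the uniform convergence $\Phi_{\nu_n}\to\Phi_{\nu(z)}$.

Finally, $s_n$ is bounded and $z\cdot\nu(z)=c(\nu(z))$. Hence $\vartheta(x_n)=o(|x_n|)$. Since the sequence was arbitrary, (b) follows. $\square$

**Proof of Theorem 2.** (a) The first two assertions follow from (6.1) and Proposition 11.

The set $P(z)$ is bounded, and $p\cdot z=1$ on it. So $\max_{P(z)}p\cdot k\le\tau+C|k-\tau z|$ for all $\tau$ and $k$. Apply (1.3) with $\pm(\tau,k)$ and use the bound on $v_t$. This gives
$$|v(t+\tau,x+k)-v(t,x)|\le C|k-\tau z|.$$
As $\nabla v$ is bounded, $v(t,x)$ is a well-defined Lipschitz function of $(x\bmod\mathbb Z^N,\ x-tz)$. Extend this function to a Lipschitz function $\mathcal V$ on $\mathbb T^N\times\mathbb R^N$.

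(b) Suppose that every nontrivial element of $\mathcal A$ is a pulsating front. Consider the continuous vector field
$$S_T(x)=T^{-1}\big(h(x+Te_i)-h(x)\big)_{1\le i\le N},$$
where the $e_i$ are the coordinate vectors. Fix a small $\varepsilon>0$, and take $T$ large.

For every sufficiently large $|x|$ there are $z\in\partial W$ and $p\in P(z)$ with
$$|\hat x-\hat z|<\varepsilon,\qquad|S_T(x)-p|<\varepsilon.$$
Indeed, along any sequence $|x_n|\to\infty$ we can recentre at $(h(x_n),x_n)$ and apply (6.1), Proposition 11(i) and (4.2).

Since $p\cdot\hat z=1/|z|$ is bounded below, $S_T(x)\cdot x>0$ on a large sphere. On that sphere $S_T/|S_T|$ is homotopic to $x\mapsto\hat x$, so it maps onto the unit sphere.

The set $\bigcup_{z\in\partial W}P(z)$ is compact and does not contain $0$. Letting $\varepsilon\to0$, we see that it contains a vector in every direction. This means that $c(e)=\max_{z\in\overline W}z\cdot e$ for every unit vector $e$, contrary to the hypothesis. $\square$

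**Proof of Theorem 3.** The solution is $U$-admissible, and $U$ is asymptotically convex. Let $v$ be a nontrivial limit along $(t_n,j_n)$. Since $v(0,0)>0$, (K4) gives $\operatorname{dist}(j_n,U+t_nW)=o(t_n)$. Hence $v\in\mathcal A_z$ for some $z\in\overline W$.

All points of $\partial W$ are regular; in case (a), $W$ is a ball. By Proposition 11, $v$ is a pulsating front. In case (a) it is the planar front, by the uniqueness in (K1). $\square$
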